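\documentclass[reqno,11pt]{amsart}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}

\title[Negative Schouten tensor on closed manifolds]{Negative Schouten tensor, $\sigma_k$-curvature and volume of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed manifold of dimension $n\geq5$ admits a metric with negative definite Schouten tensor. This strengthens Lohkamp's theorem on the existence of metrics of negative Ricci curvature, and it is false in dimensions three and four. It follows from a more precise result: every closed manifold of dimension $n\geq4$ carries metrics of negative Ricci curvature for which, at each point, $n-1$ Ricci eigenvalues agree up to an arbitrarily small relative error and the remaining one is larger in absolute value by a factor of at most $\sqrt n+3/2$. We deduce that, for $n\geq5$ and $2\leq k\leq n$, every closed $n$-manifold has smooth negative $k$-admissible metrics of constant $\sigma_k$-curvature, and that for a fixed constant their volumes are dense in $(0,\infty)$. We also construct almost Einstein metrics with arbitrary conformal infinity on compact manifolds built from handles of index at most $n-2$.
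\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a connected Riemannian manifold, $n\geq3$. The part of its curvature which is not contained in the Weyl tensor $W_g$ is described by the Schouten tensor
\begin{equation}\label{schouten}
A_g=\frac1{n-2}\left(Ric_g-\frac{R_g}{2(n-1)}g\right).
\end{equation}
The $k$-th elementary symmetric function of the eigenvalues of $A_g$ is the $\sigma_k$-curvature $\sigma_k(g)$. Let $\Gamma_k$ be the cone of symmetric matrices on which $\sigma_1,\dots,\sigma_k$ are positive. The metric is called \emph{positive $k$-admissible} if $A_g\in\Gamma_k$ everywhere, and \emph{negative $k$-admissible} if $-A_g\in\Gamma_k$ everywhere. These are the standard conditions which make the $\sigma_k$-curvature equation elliptic in a conformal class. They become stronger as $k$ grows, and for $k=n$ they say that $A_g$ is definite.

Two basic questions are which closed manifolds carry admissible metrics, and whether the $\sigma_k$-curvature of such metrics controls their volume. Much is known in the positive case. M. Andrade, T. Cruz and A. Silva Santos \cite{ACS}, and independently J. Chen, Y. Fang, Y. He and J. Zhong \cite{CFHZ}, showed that $\sigma_2(g)\geq\sigma_2(g_0)$ implies the volume inequality $V(g)\leq V(g_0)$ when $g$ is close to a strictly stable positive Einstein metric $g_0$. For $k>n/2$, positive admissibility forces the fundamental group to be finite, and volume comparison with the sphere holds globally. This comparison is due to M. J. Gursky and J. A. Viaclovsky \cite{GV2} for $n=3,4$, and to M. Lai \cite{Lai}, using an inequality of K.-K. Kwong \cite{Kwong}, in general.

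This paper answers both questions in the negative case for $n\geq5$. For $k=1$, T. Aubin \cite{Aubin} proved that negative scalar curvature is unobstructed. After work of L. Z. Gao and S.-T. Yau \cite{GY} and R. Brooks \cite{Brooks} in dimension three, J. Lohkamp \cite{L1} proved the same for the Ricci curvature.

\begin{theorem}[J. Lohkamp]\label{lohkamp}
For each $n\geq3$ there are constants $a(n)>b(n)>0$ such that every closed $n$-manifold has a metric with $-a(n)g<Ric_g<-b(n)g$.
\end{theorem}

For $k\geq2$, admissibility requires a definite amount of pinching of the Ricci eigenvalues, and it does restrict the topology in low dimensions. A negative $2$-admissible metric on a three-manifold has negative sectional curvature. In dimension four, the Gauss-Bonnet-Chern formula
\begin{equation}\label{GBC}
8\pi^2\chi(M)=\int_M\left(\frac14|W_g|^2+4\sigma_2(g)\right)dv_g
\end{equation}
shows that $\sigma_2(g)>0$ implies $\chi(M)>0$. This is the mechanism behind the Berger and Hitchin-Thorpe obstructions to Einstein metrics \cite[Chapter 6]{Besse}. In higher dimensions, existence results on closed manifolds have usually taken admissibility, or a weak form of it, as a hypothesis; see \cite{GV1,Yuan2}. Manifolds with boundary are different, since Gromov's $h$-principle \cite{Gromov} applies to them. For constructions and obstructions in that setting when the conformal class or the boundary metric is prescribed, see R. Yuan \cite{Yuan1,Yuan2}, H. Fang and M. J. Gursky \cite{FG}, and W. Wang and J. Zhu \cite{WZ}. A different extension of Aubin's theorem, in which the Weyl tensor is pinched, was given by G. Catino \cite{Catino}.

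We write $\lambda_1\leq\dots\leq\lambda_n$ for the eigenvalues of $-Ric_g$ at a point, and we set
$$L_n=\frac{3+\sqrt{4n-3}}2<\sqrt n+\frac32 .$$
Our main result says that every closed manifold of dimension at least four is pointwise almost Einstein, except for a single eigenvalue which obeys an explicit bound.

\begin{theoremletter}\label{thmA}
Let $M^n$ be a closed manifold, $n\geq4$, and let $\varepsilon>0$ and $L>L_n$. Then $M$ has a smooth metric $g$ such that, at every point,
\begin{equation}\label{pinch}
\lambda_1>0,\qquad \lambda_{n-1}<(1+\varepsilon)\lambda_1,\qquad \lambda_n<L\lambda_1 .
\end{equation}
Moreover, $g$ can be chosen with $Ric_g\leq-g$ and with arbitrarily large volume.
\end{theoremletter}

For $n=4$ we have $L_4\approx3.30$, and the statement is false for every $L<3$ (Lemma \ref{lowdim}). Unlike the bounds in Theorem \ref{lohkamp}, the pinching \eqref{pinch} is pointwise. We do not know whether the exceptional eigenvalue can be removed when $n\geq5$.

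The inequality $L_n<n-1$ holds exactly when $n\geq5$, and this is what is needed to control the sign of \eqref{schouten}.

\begin{theoremletter}\label{thmB}
Every closed manifold of dimension $n\geq5$ admits a metric with negative definite Schouten tensor. More precisely, it admits metrics of arbitrarily large volume satisfying
$$A_g\leq-\frac12g\qquad\mbox{and}\qquad Ric_g<\frac{R_g}{n+\sqrt n+\frac12}\,g<0 .$$
\end{theoremletter}

Thus, for each $2\leq k\leq n$, negative $k$-admissible metrics exist on all closed $n$-manifolds if and only if $n\geq5$. The volume behaves in the same way. A hyperbolic metric has $A_g=-\frac12g$, and by \eqref{GBC} it maximizes the volume among all metrics with $\sigma_2(g)\geq\frac32$ on a closed hyperbolic four-manifold. Theorem \ref{thmB} shows that this global comparison fails on every closed hyperbolic manifold of higher dimension, for every $\sigma_k$.

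Gursky and Viaclovsky \cite{GV1} used Theorem \ref{lohkamp} to find, on every closed manifold, a metric of negative Ricci curvature with $\det(Ric_g)$ constant. Their method applies to the tensors $Ric_g-\frac{t}{2(n-1)}R_gg$ with $t<1$. It stops short of the Schouten tensor, because their $C^2$ estimate breaks down at $t=1$. By allowing the conformal class to move we obtain smooth solutions in this case, in the spirit of the theorem of J. L. Kazdan and F. W. Warner \cite{KW} on scalar curvature.

\begin{theoremletter}\label{thmC}
Let $M^n$ be a closed manifold, $n\geq5$, let $2\leq k\leq n$, and let $f$ be a smooth positive function on $M$. Then $M$ has smooth negative $k$-admissible metrics with $(-1)^k\sigma_k(g)=f$. The volumes of these metrics form a dense subset of $(0,\infty)$.
\end{theoremletter}

In particular, for $n\geq5$ and $K>0$ the space $\mathcal M^K$ of metrics with $\sigma_2(g)=K$, which is discussed in \cite{ACS}, is nonempty on every closed manifold. The volume functional has infimum $0$ and supremum $\infty$ on it, even among admissible metrics.

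One ingredient of Theorem \ref{thmA} may be of separate interest.

\begin{theoremletter}\label{thmD}
Let $U^n$, $n\geq3$, be a compact manifold built from handles of index at most $n-2$. Let $\gamma$ be any metric on $\partial U$ and let $\varepsilon>0$. Then the interior of $U$ has a complete metric with $|Ric_g+(n-1)g|_g<\varepsilon$ which equals $dt^2+e^{2t}\gamma$ on a collar $[t_0,\infty)\times\partial U$.
\end{theoremletter}

Let us outline the proof of Theorem \ref{thmA}. We embed in $M$ a product $\Omega$ of hyperbolic manifolds, one of which has truncated cusps, in such a way that Theorem \ref{thmD} applies to the complement $U$. The use of a hyperbolic piece as a source of negative curvature goes back to \cite{GY,Brooks}. The two metrics do not match. The cross sections of the end of $U$ are huge compared with the curvature radius, whereas $\partial\Omega$ has fixed size, and rescaling does not change these ratios. The main step is the construction of a cylinder along which this ratio decreases. We expand the cross section faster in one direction than in the others, by a factor $p$, and we use each direction in turn. After a full cycle the cross section has its original shape, and the curvature radius has grown more than the cross section provided $(p-1)(p-2)>n-1$. This is the origin of $L_n$.

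Section \ref{sec2} collects the formulae we need. Theorem \ref{thmD} is proved in Section \ref{sec3}. The cylinders are constructed in Section \ref{sec4}, and in Section \ref{sec5} we assemble the pieces to prove Theorems \ref{thmA} and \ref{thmB}. Section \ref{sec6} contains the proof of Theorem \ref{thmC}.

\section{Background}\label{sec2}

We denote by $\cR_g$ the endomorphism $-g^{-1}Ric_g$, so that $\cR_{c^2g}=c^{-2}\cR_g$. Consider a metric $G=dt^2+g_t$ on $I\times X$, where $I$ is an interval. Put $B=\frac12g_t^{-1}g_t'$ and $H=\tr B$. By the Riccati, Gauss and Codazzi equations, the normal and tangential blocks of $\cR_G$ are
\begin{equation}\label{collar}
H'+\tr B^2\qquad\mbox{and}\qquad B'+HB+\cR_{g_t},
\end{equation}
and the mixed block is the $1$-form $dH-\operatorname{div}_{g_t}B$ on $X$. Multiplying $g_t$ by a constant does not change $B$. This gives the following lemma.

\begin{lemma}\label{large}
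Suppose that $I$ is compact and that the metrics $g_t$ are invariant under a cocompact group action on $X$. Then $G_s=dt^2+s^2g_t$ satisfies, uniformly as $s\to\infty$,
$$\cR_{G_s}=(H'+\tr B^2)\oplus(B'+HB)+O(s^{-1}).$$
\end{lemma}

Under a conformal change the Schouten tensor transforms by
\begin{equation}\label{conf}
-A_{e^{2u}g}=-A_g+\nabla^2u-du\otimes du+\tfrac12|du|^2g .
\end{equation}
We shall use the following facts from G\aa rding's theory \cite{Garding}. If $S\in\Gamma_k$, then the derivative of $\sigma_k$ at $S$ is a positive definite matrix. For each symmetric matrix $Z$ there are real numbers $m_1,\dots,m_k$ such that
\begin{equation}\label{garding}
\sigma_k(S+tZ)=\sigma_k(S)\prod_{i=1}^k(1+tm_i),
\end{equation}
and $S+tZ\in\Gamma_k$ if and only if all the factors $1+tm_i$ are positive.

The next lemma justifies the statements on low dimensions made in the introduction.

\begin{lemma}\label{lowdim}
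The manifolds $\Sp^3$ and $T^4$ have no negative $2$-admissible metric. If $L<3$ and $\varepsilon$ is small, then $T^4$ has no metric satisfying \eqref{pinch}.
\end{lemma}

\begin{proof}
If $-A_g\in\Gamma_2$, then $\sigma_1(g)g-A_g$ is negative definite. In dimension three its eigenvalues are the principal sectional curvatures, so the manifold is aspherical. For $T^4$, formula \eqref{GBC} excludes $\sigma_2(g)>0$. Finally, if $n=4$ and $\cR_g$ has eigenvalues $(1,1,1,\Lambda)$, then $\sigma_2(g)=\Lambda(3-\Lambda)/12$. This is positive for $1\leq\Lambda\leq L<3$, and remains so for nearby eigenvalues.
\end{proof}

\section{Almost Einstein Metrics on Manifolds with Boundary}\label{sec3}

Let $U^n$ be a compact manifold with boundary. We call a metric $g$ on its interior an \emph{$\varepsilon$-filling} if $|Ric_g+(n-1)g|_g<\varepsilon$ and if, for some boundary defining function $\varrho$, the metric $\bar g=\varrho^2g$ extends smoothly to $U$ with $|d\varrho|_{\bar g}=1$ on $\partial U$. We show that the existence of an $\varepsilon$-filling is preserved when a handle of index at most $n-2$ is attached. The scheme is that of the surgery theorem of Gromov and Lawson \cite{GL}. For boundary connected sums of exact Einstein metrics, see R. Mazzeo and F. Pacard \cite{MP}.

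\subsection{Two preliminary lemmas}

\begin{lemma}\label{infinity}
If $U$ has an $\varepsilon$-filling, then for every metric $\gamma$ on $\partial U$ it has an $\varepsilon$-filling which equals $\varrho^{-2}(d\varrho^2+\gamma)$ on a collar of the boundary.
\end{lemma}

\begin{proof}
The conformal transformation law for the Ricci tensor gives
\begin{equation}\label{AH}
|Ric_g+(n-1)g|_g\leq C\left(\big||d\varrho|^2_{\bar g}-1\big|+\varrho|\bar\nabla^2\varrho|_{\bar g}+\varrho^2|Ric_{\bar g}|_{\bar g}\right).
\end{equation}
In a suitable collar, $\bar g=d\varrho^2+\gamma_0+e$, where $e$ is a smooth tensor vanishing at $\varrho=0$. Let $\chi$ be a cutoff function which is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$, and replace $e$ by $\chi(\varrho/\eta)e$. On $\{\varrho\leq\eta\}$ this tensor is $O(\eta)$, its first derivatives are bounded, and its second derivatives are $O(\eta^{-1})$. So the right side of \eqref{AH} is $O(\eta)$ there. For small $\eta$ we get an $\varepsilon$-filling which equals $dt^2+e^{2t}\gamma_0$ for large $t=-\log\varrho$.

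Next replace $\gamma_0$ by $\gamma_0+\chi(\eta(t-T))(\gamma-\gamma_0)$. For $t\geq T$ we have $B=\mathrm{Id}+O(\eta)$ and $B'=O(\eta)$, while the intrinsic and mixed terms in \eqref{collar} are $O(e^{-T})$. Hence $\cR=(n-1)\mathrm{Id}+O(\eta+e^{-T})$. Take $\eta$ small and $T$ large.
\end{proof}

The metric on a handle is built from doubly warped Einstein metrics of the type studied by C. B\"ohm \cite{Bohm}. We need a family in which the curvature of the core varies from $-1$ to $0$, so we include a proof.

\begin{lemma}\label{model}
Let $j,l\geq1$ with $j+l=n-1$, and let $\eta>0$. There are functions $a(\rho,\delta)$ and $b(\rho,\delta)$ on $[0,\infty)\times[0,1]$, and a number $\rho_0$, with the following properties.
\begin{enumerate}
\item[(a)] The functions $a$ and $b/\rho$ are smooth and positive functions of $(\rho^2,\delta)$, both equal $1$ at $\rho=0$, and $a\geq1$.
\item[(b)] $a(\rho,1)=\cosh\rho$ and $b(\rho,1)=\sinh\rho$.
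\item[(c)] For $\rho\geq\rho_0$, the quotients $a/\cosh\rho$ and $b/\sinh\rho$ depend only on $\delta$.
\item[(d)] For every Riemannian manifold $(N^j,h)$ and every constant $\delta\in[0,1]$, the metric $G_\delta=d\rho^2+a^2h+b^2g_{\Sp^l}$ on $N\times\R^{l+1}$ satisfies
$$|Ric_{G_\delta}+(n-1)G_\delta|\leq\eta+|Ric_h+(j-1)\delta h|_h .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=a'/a$, $y=b'/b$ and $H=jx+ly$. If $Ric_h=-(j-1)\delta h$, then by \eqref{collar} the equation $\cR_{G_\delta}=(n-1)\mathrm{Id}$ reads
\begin{align}
x'+Hx+(j-1)\delta a^{-2}&=n-1,\label{E1}\\
H'+jx^2+ly^2&=n-1,\label{E2}\\
y'+Hy-(l-1)b^{-2}&=n-1.\label{E3}
\end{align}
Substitute $s=\rho^2$, $\log a=s\xi_0$, $x=\rho\xi_1$, $y=\rho^{-1}+\rho\xi_2$, and denote $\rho\frac d{d\rho}$ by a dot. Equations \eqref{E1} and \eqref{E2} become the smooth autonomous system
\begin{gather*}
\dot s=2s,\qquad\dot\xi_0=-2\xi_0+\xi_1,\qquad \dot\xi_1=-(l+1)\xi_1+n-1-(j-1)\delta+O(s),\\
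\dot\xi_2=-3\xi_2+\tfrac1l\big(n-1-j(\xi_1+\dot\xi_1)\big)+O(s).
\end{gather*}
It has a unique equilibrium, with eigenvalues $2,-2,-(l+1),-3$. The unstable manifold is locally a smooth graph over the $s$-axis and depends smoothly on $\delta$. This gives, near $\rho=0$, a unique solution of \eqref{E1} and \eqref{E2} with the smoothness and initial values in (a). Uniqueness gives (b). If $e$ is the difference of the two sides of \eqref{E3}, the contracted Bianchi identity yields $e'=-2ye$, so $b^2e$ is constant. The metric is smooth at $\rho=0$, so $e$ is bounded there and therefore $e=0$.

Let $J=a^jb^l$. Then $(Jy)'\geq J$, and $(Jx)'\geq J$ as long as $a\geq1$. Since $\xi_1(0)>0$, it follows that $x,y>0$ and $a>1$ for $\rho>0$. By \eqref{E2} we have $H'\leq n-1-H^2/(n-1)$, so $H\leq(n-1)\coth\rho$. Thus the solution exists for all $\rho$, and $x,y$ are bounded on $[1,\infty)$. On this interval $x'\geq1-Cx$ and $y'\geq1-Cy$, so $x,y\geq c>0$ on $[2,\infty)$ and $a,b\to\infty$. Now \eqref{E1} and \eqref{E3} give $H'=(n-1)^2-H^2+o(1)$, so $H\to n-1$. The same two equations then show that $x,y\to1$ and $x',y'\to0$. All these limits are uniform in $\delta$.

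On $[\rho_0-1,\rho_0]$ interpolate, with a fixed cutoff function, from $(x,y)$ to $(\tanh\rho,\coth\rho)$, and recover $a,b$ by integration. Then (a), (b) and (c) hold, and \eqref{E1}--\eqref{E3} hold up to an error which tends to zero uniformly as $\rho_0\to\infty$. For a general $h$, the only additional term in $Ric_{G_\delta}$ is $Ric_h+(j-1)\delta h$. As $a\geq1$, we obtain (d).
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

By Lemma \ref{infinity} it suffices to find an $\varepsilon$-filling. Hyperbolic space is an $\varepsilon$-filling of a $0$-handle. Suppose that $U$ has an $\varepsilon$-filling and that $U'$ is obtained by attaching a $j$-handle along $\Sp^{j-1}\times\D^{l+1}\subset\partial U$, where $1\leq j\leq n-2$ and $l=n-1-j$.

By Lemma \ref{infinity} we may assume that, near the attaching sphere, the filling is
$$\varrho^{-2}\left(d\varrho^2+|dz|^2+g_{\Sp^{j-1}}\right),\qquad z\in\D^{l+1}.$$
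Put $\varrho=e^{-\sigma}/\cosh\rho$ and $z=e^{-\sigma}(\tanh\rho)\,\omega$ with $\omega\in\Sp^l$. For all large $\sigma_0$, the metric on the region $\sigma\geq\sigma_0$ becomes
\begin{equation}\label{halfball}
d\rho^2+\cosh^2\rho\,\big(d\sigma^2+e^{2\sigma}g_{\Sp^{j-1}}\big)+\sinh^2\rho\;g_{\Sp^l}.
\end{equation}

Fix $a,b$ as in Lemma \ref{model} with $\eta=\varepsilon/2$. Given a small $\tau>0$, choose $\sigma_1$ and a smooth function $v:[\sigma_0,\sigma_1]\to[0,1]$ which equals $1$ on $[\sigma_0,\sigma_0+1]$, vanishes near $\sigma_1$, and satisfies $|v'|+|v''|\leq\tau$. Define $\phi$ by $\phi'=v\phi$ and $\phi(\sigma_0)=e^{\sigma_0}$. The sectional curvatures of $h=d\sigma^2+\phi^2g_{\Sp^{j-1}}$ on radial and tangential planes are $-v^2-v'$ and $-v^2+\phi^{-2}$. Close up the end $\sigma=\sigma_1$ with a disc, carrying $\phi(\sigma_1)^2$ times a fixed metric which is a unit cylinder near its boundary. We obtain a metric $h$ on $N=\D^j$. Let $\delta=v^2$, extended by zero to $N$. Since $\phi\geq e^{\sigma_0}$,
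$$|Ric_h+(j-1)\delta h|_h\leq C(\tau+e^{-2\sigma_0}),\qquad|\nabla\delta|_h+|\nabla^2\delta|_h\leq C\tau .$$

On $N\times\R^{l+1}$ consider
$$G=d\rho^2+a(\rho,\delta)^2h+b(\rho,\delta)^2g_{\Sp^l},$$
where $\delta$ is now this function on $N$. At a point where $\delta=\delta_0$, the tensor $G-G_{\delta_0}$ vanishes, and its first two covariant derivatives with respect to $G_{\delta_0}$ are bounded by $C\tau$. Here $C$ depends only on $a$ and $b$. For $\rho\leq\rho_0$ this follows from (a) and compactness, and for $\rho\geq\rho_0$ it follows from (c) and the boundedness of $a'/a$ and $b'/b$. By (d),
$$|Ric_G+(n-1)G|\leq\frac\varepsilon2+C(\tau+e^{-2\sigma_0})<\varepsilon$$
if $\tau$ is small and $\sigma_0$ is large.

By (b), $G$ coincides with \eqref{halfball} for $\sigma_0\leq\sigma\leq\sigma_0+1$. We may therefore replace the region $\sigma\geq\sigma_0$ by $(N\times\R^{l+1},G)$. In the compactification, this removes the product of $\Sp^{j-1}$ with a small half ball, and glues in $\D^j\times\D^{l+1}$ along the product of $\Sp^{j-1}$ with the hemisphere. The result is $U'$. Finally, let $\tilde\sigma$ be a smooth function on $N$ which equals $\sigma$ near $\partial N$, and use $1/\cosh\rho$ as a boundary coordinate. By (c), the defining function $e^{-\tilde\sigma}/\cosh\rho$ has the properties required in the definition of a filling. So $U'$ has an $\varepsilon$-filling, and the theorem follows by induction. \qed

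\section{Pinched Metrics on Cylinders}\label{sec4}

Fix $n\geq4$, $\varepsilon>0$ and $L_n<p_0<L$. We call a metric \emph{pinched} if it satisfies \eqref{pinch}. This is an open and scale invariant condition on $\cR_g$. It holds whenever the eigenvalues are $(\lambda,\dots,\lambda,\mu)$ with $0<\lambda\leq\mu\leq p_0\lambda$. The inequality $p_0>L_n$ gives
\begin{equation}\label{p0}
(p_0-1)(p_0-2)>n-1 .
\end{equation}

Throughout this section $q\in\{1,2\}$, and $(Y,g_Y)$ is a closed manifold of dimension $d=n-1-q\geq2$ with $Ric_{g_Y}=-g_Y$. We assume that the bundle $\R^q\oplus TY$ over $Y$ is a direct sum of line bundles. Put
$$X=\R^q\times Y,\qquad\gamma=\sum_{i=1}^qd\theta_i^2+g_Y .$$
An object on $X$ is called \emph{invariant} if the translations of $\R^q$ preserve it. By our assumption and Gram-Schmidt orthogonalization, $TX$ is the $\gamma$-orthogonal sum of $n-1$ invariant line fields. We write $C_s$ for the germ at $t=0$ of the metric
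$$dt^2+s^2e^{2t}\gamma .$$
The parameter $s$ measures the size of the cross section relative to the curvature radius.

\subsection{Decreasing the relative size}

Let $\hat\gamma$ be an invariant metric on $X$, and let $\Pi$ be the $\hat\gamma$-orthogonal projection onto an invariant line field. Let $p(u)$, $u\geq0$, be a smooth function with values in $[1,p_0]$ which equals $1$ near $u=0$. Define
$$\beta=\frac{p(p-1)}{n-3+p},\qquad \nu=n-2+p-\beta=\frac{(n-2)(n-3+2p)}{n-3+p}\geq n-1 .$$
Given $x(0)>0$, set
\begin{equation}\label{stretch}
x(u)=x(0)e^{-\int_0^u\beta},\qquad dt=\frac{du}{x},\qquad g_t=e^{2u}\hat\gamma|_{\ker\Pi}+e^{2\int_0^up}\,\hat\gamma|_{\operatorname{im}\Pi}.
\end{equation}
We call this family a \emph{stretching} along the line field. It has $B=x(\mathrm{Id}+(p-1)\Pi)$, $H=(n-2+p)x$ and $x'=-\beta x^2$. Writing $p_u=dp/du$, we compute
\begin{equation}\label{eig}
\begin{split}
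B'+HB&=x^2\big(\nu(\mathrm{Id}-\Pi)+(p\nu+p_u)\Pi\big),\\
H'+\tr B^2&=x^2\big(p_u-\beta(n-2+p)+n-2+p^2\big)=x^2(\nu+p_u).
\end{split}
\end{equation}
We always take $|p_u|$ so small that these $n$ eigenvalues satisfy \eqref{pinch} and are at least $2x^2$. By Lemma \ref{large}, on any compact interval the metric $dt^2+s^2g_t$ is then pinched, with $\lambda_1\geq x^2$, for all large $s$.

\begin{proposition}\label{cycle}
There are constants $D>E>1$ and $s_*>0$ with the following property. For every $s\geq s_*$ and every integer $m\geq1$, the product of a compact interval with $X$ has an invariant pinched metric, with $\lambda_1\geq1$, which begins with $D^{-2m}C_{s(D/E)^m}$ and ends with $C_s$.
\end{proposition}

\begin{proof}
Let $p:[0,u_1]\to[1,p_0]$ rise slowly from $1$ to $p_0$, stay equal to $p_0$ on a long interval, and return slowly to $1$, with $p=1$ near both endpoints. Start from $\hat\gamma=\gamma$ and $x=1$, and perform the corresponding stretching successively along each of the $n-1$ orthogonal line fields. Each stretching starts from the final values of $g_t$ and $x$ of the previous one. The line fields remain orthogonal, and the pieces fit together to a smooth family $g_t$, $t\in[0,T]$. Every direction has been stretched exactly once. Therefore $g_t=e^{2t}\gamma$ near $t=0$ and $g_t=E^2e^{2(t-T)/D}\gamma$ near $t=T$, where
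$$\log E=\int_0^{u_1}(n-2+p)\,du,\qquad\log D=(n-1)\int_0^{u_1}\beta\,du .$$
Subtracting, we find
$$\log\frac DE=(n-2)\int_0^{u_1}\frac{(p-1)(p-2)-(n-1)}{n-3+p}\,du .$$
By \eqref{p0}, this is positive if the interval on which $p=p_0$ is long enough. We fix such a function $p$.

There is $s_*$ such that, for all $s\geq s_*$, the metric $G_s=dt^2+s^2g_t$ is pinched and has $\lambda_1\geq D^{-2}$. It begins with $C_s$. The substitution $t-T=D\tilde t$ shows that it ends with $D^2C_{sE/D}$. Put $s_i=s(D/E)^i\geq s_*$. For $i\geq1$, the metric $D^{-2i}G_{s_i}$ is pinched, has $\lambda_1\geq1$, begins with $D^{-2i}C_{s_i}$, and ends with $D^{-2(i-1)}C_{s_{i-1}}$. Concatenate these metrics for $i=m,m-1,\dots,1$.
\end{proof}

\subsection{Transition to a product cusp}

\begin{proposition}\label{transition}
For every sufficiently large $s$ there is an invariant pinched metric of class $C^2$ on $[0,\infty)\times X$ which begins with $C_s$ and, for large $t$, equals
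\begin{equation}\label{cusp}
dt^2+e^{2t\sqrt{\kappa_*/q}}\,\gamma_*+b_*^2g_Y .
\end{equation}
Here $\gamma_*$ is a Euclidean metric on $\R^q$, and $\kappa_*\in(0,1]$ and $b_*$ are constants with $\kappa_*b_*^2\geq\frac12$. Moreover, $\lambda_1\geq\kappa_*/2$ everywhere.
\end{proposition}

\begin{proof}
We use metrics of the form $dt^2+\sum_{i=1}^q\ell_i(t)^2d\theta_i^2+b(t)^2g_Y$. Put
$$y_i=\frac{\ell_i'}{\ell_i},\qquad x=\frac{b'}b,\qquad\kappa=b^{-2},\qquad J=b^d\prod_i\ell_i,\qquad H=\frac{J'}J=xd+\sum_iy_i .$$
Statements about $y_2$ are to be ignored when $q=1$. By \eqref{collar}, $\cR$ is diagonal. Its tangential eigenvalues are $y_i'+Hy_i$ and, with multiplicity $d$, $x'+Hx+\kappa$. Their sum exceeds the normal eigenvalue by
$$Q=H^2-\tr B^2+\kappa d,\qquad\mbox{where }\tr B^2=x^2d+\sum_iy_i^2 .$$

\smallskip
\emph{Step 1: a system of ordinary differential equations.} Define locally Lipschitz functions of $(x,y_i,\kappa)$ by
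$$\lambda=\max\left\{\kappa,\frac Q{n-3+p_0}\right\},\qquad\mu=Q-(n-3)\lambda .$$
Then $\mu\leq p_0\lambda$, with equality if $Q\geq(n-3+p_0)\kappa$. Consider the system
\begin{equation}\label{system}
x'=\lambda-\kappa-Hx,\qquad y_1'=\mu-Hy_1,\qquad y_2'=\lambda-Hy_2,\qquad\kappa'=-2x\kappa .
\end{equation}
A solution with $\kappa>0$ defines a $C^2$ metric. Its tangential eigenvalues are $\mu$ and, with multiplicity $n-2$, $\lambda$. Its normal eigenvalue is $\mu+(n-2)\lambda-Q=\lambda$. Thus $H'=\lambda-\tr B^2$. Also
$$\tfrac12(\tr B^2)'=\lambda H+(\mu-\lambda)y_1-H\tr B^2-x\kappa d,$$
and hence
\begin{equation}\label{Qprime}
Q'=-2(\mu-\lambda)y_1 .
\end{equation}

\smallskip
\emph{Step 2: the initial part.} Let $g_t$ be a stretching of $\gamma$ along $\partial/\partial\theta_1$, with $x(0)=1$, in which $p$ rises slowly to $p_0$ and equals $p_0$ for $t\geq t_0$. The metric $dt^2+s^2g_t$ has the above form and begins with $C_s$. Solve \eqref{system} for $t\geq t_0$, with the values of this metric at $t_0$ as initial data. Thus $x(t_0)=y_2(t_0)=x_0$ and $y_1(t_0)=p_0x_0$, with $x_0>0$ independent of $s$, while $\kappa(t_0)$ is a constant multiple of $s^{-2}$.

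If $\kappa=0$, $y_2=x$ and $y_1=p_0x$, then $Q=(n-2)(n-3+2p_0)x^2$, so $\lambda=\nu x^2$ and $\mu=p_0\nu x^2$. By \eqref{eig}, the functions $x,y_i$ of the stretching therefore solve \eqref{system} with $\kappa\equiv0$. As $s\to\infty$, our solution converges to this one in $C^1([t_0,t_0+1])$. On this interval use a fixed cutoff function to interpolate $\log\ell_i$ and $\log b$ from their values for $dt^2+s^2g_t$ to their values for the solution. For large $s$ the resulting metric on $[0,t_0+1]\times X$ is pinched, and $\lambda_1\geq c_0$ with $c_0>0$ independent of $s$. We also take $s$ so large that $\kappa(t_0)\leq\min\{1,c_0\}$ and $Q(t_0)>(n-2)\kappa(t_0)$.

\smallskip
\emph{Step 3: the solution is global and pinched.} Since $(Jx)'=J(\lambda-\kappa)\geq0$, we have $x>0$. Put $z=Q/\kappa$. By \eqref{Qprime},
\begin{equation}\label{zprime}
z'=-2y_1\frac{\mu-\lambda}\kappa+2xz .
\end{equation}
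If $z=n-2$, then $\lambda=\mu=\kappa$ and $z'>0$. Hence $z>n-2$ for all times. This gives $Q\geq(n-2)\lambda$, that is,
$$0<\kappa\leq\lambda\leq\mu\leq p_0\lambda .$$
So the metric is pinched. Next, $(Jy_2)'>0$, $(J(y_1-y_2))'\geq0$, and
$$(J(y_1-p_0x))'=J(\mu-p_0\lambda+p_0\kappa)>0,$$
because either $\mu=p_0\lambda$ or $\lambda=\kappa$. It follows that
\begin{equation}\label{order}
0<y_2\leq y_1,\qquad0<p_0x\leq y_1 .
\end{equation}
Now $Q$ and $\kappa$ are nonincreasing, so $\lambda$ and $\mu$ are bounded. By \eqref{system}, the positive functions $x,y_i$ grow at most linearly. Thus the solution exists for all $t\geq t_0$.

\smallskip
\emph{Step 4: convergence.} We have $J''=(JH)'\geq\mu J\geq\kappa J$. Since $d\geq2$, we also have $(\kappa J)'=(H-2x)\kappa J\geq0$. Therefore $J\geq ct^2$ for some $c>0$ and all large $t$. In particular $\int^\infty H=\infty$, and \eqref{order} gives $\int^\infty y_1=\infty$.

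When $z\geq n-3+p_0$, \eqref{zprime} and \eqref{order} give
$$(\log z)'\leq-2\left(\frac{p_0-1}{n-3+p_0}-\frac1{p_0}\right)y_1 .$$
The constant in parentheses is positive, since $p_0(p_0-2)>n-3$ by \eqref{p0}. Hence $z<n-3+p_0$ for all large $t$. From then on $\lambda=\kappa$, so $Jx$ is constant and $x=O(t^{-2})$. Consequently $\kappa$ decreases to a limit $\kappa_*>0$. Equation \eqref{zprime} becomes
$$(z-n+2)'=-2y_1(z-n+2)+2xz .$$
As $xz$ is integrable and $y_1$ is not, $z\to n-2$. Thus $\lambda,\mu\to\kappa_*$. Adding the equations \eqref{system} with their multiplicities, we get $H'=q\kappa_*-H^2+o(1)$, so $H\to\sqrt{q\kappa_*}$. It follows from \eqref{system} that $y_i\to\sqrt{\kappa_*/q}$ and that $x,x',y_i'\to0$.

Finally, on $[T,T+1]$ interpolate from $(y_i,x)$ to the constants $(\sqrt{\kappa_*/q},0)$, and recover $\ell_i,b$ by integration. For $t\geq T+1$ the metric has the form \eqref{cusp}. As $T\to\infty$ we have $b_*^{-2}\to\kappa_*$, and $\cR\to\kappa_*\mathrm{Id}$ uniformly on $\{t\geq T\}$. On $\{t\leq T\}$ we have $\lambda_1\geq\kappa_*$ by Steps 2 and 3. A large $T$ gives the result.
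\end{proof}

\section{Pinched Metrics on Closed Manifolds}\label{sec5}

\subsection{A decomposition}

Let $q=1$ if $n$ is even and $q=2$ if $n$ is odd. Let $P^{q+1}$ be a pair of pants if $q=1$, and the exterior of the figure-eight knot if $q=2$. In both cases $P$ is obtained from a complete hyperbolic manifold of finite volume by cutting off its cusps along horospherical $q$-tori \cite{Thurston}. We fix one such metric on $P$.

\begin{lemma}\label{topology}
Let $M^n$ be closed and connected, $n\geq4$. There is a product $Y$ of closed hyperbolic surfaces, of dimension $n-1-q$ and arbitrarily large volume, such that
\begin{enumerate}
\item[(a)] $M=(P\times Y)\cup U$, where $\partial U=\partial P\times Y$ and $U$ is built from handles of index at most $n-2$;
\item[(b)] $\R^q\oplus TY$ is a direct sum of line bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
For compact manifolds of the same dimension, write $N\prec N'$ if $N'$ is diffeomorphic to $N$ with handles of index at least $2$ attached. Corners are always rounded. This relation is transitive. It is preserved by taking the product with a compact manifold, because indices add in a product of handles.

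Choose a handle decomposition of $M$ with one $0$-handle and $r\geq2$ one-handles. By adding cancelling pairs we can make $r$ arbitrarily large. The union of the handles of index $0$ and $1$ is $K\times\D^{n-3}$, where $K$ is a three-dimensional handlebody with $r$ one-handles, possibly nonorientable. Thus $K\times\D^{n-3}\prec M$. Turning the handles of $K$ upside down shows that $\partial K\times\D^1\prec K$. Hence
$$\partial K\times\D^{n-2}\prec M .$$
In the same way, if $\Sigma$ is the boundary of the orientable handlebody $K_2$ of genus two, then $\Sigma\times\D^1\prec K_2\prec\D^3$. So $\Sigma\times\D^c\prec\D^{c+2}$ for all $c\geq1$. Also $P\prec\D^{q+1}$: one fills two boundary circles if $q=1$, and attaches a $2$-handle along a meridian if $q=2$.

Let $i=(n-3-q)/2$ and $Y=\partial K\times\Sigma^i$. The surface $\partial K$ is connected and has Euler characteristic $2-2r$, so it has a hyperbolic metric of area $4\pi(r-1)$. We have
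$$P\times Y\prec\partial K\times\Sigma^i\times\D^{q+1}\prec\partial K\times\D^{n-2}\prec M .$$
Let $U$ be the union of the added handles and an outer collar of $\partial P\times Y$. The dual handles have index at most $n-2$, which proves (a).

Since $K$ retracts to a graph, $\R\oplus T\partial K\cong TK|_{\partial K}$ is the sum of a line bundle and a trivial plane bundle. Since $\R\oplus T\Sigma$ is trivial, (b) follows by induction on $i$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $Y$ and $U$ from Lemma \ref{topology}. The product metric on $Y$ has $Ric_{g_Y}=-g_Y$, so Section \ref{sec4} applies. The order of the following choices matters.

First fix $s\geq s_*$ for which Proposition \ref{transition} holds. Cut off the metric of that proposition at a time $t_1$ in the interior of the region where it has the form \eqref{cusp}. Scale the hyperbolic metric on $P$ to a metric $g_P$ with $Ric_{g_P}=-\kappa_*g_P$, and give $\Omega=P\times Y$ the metric $g_P+b_*^2g_Y$. This metric is locally isometric to \eqref{cusp}, so it is pinched and has $\lambda_1\geq\kappa_*/2$. For each component $\partial_\alpha P$ of $\partial P$ choose a lattice $\Lambda_\alpha\subset\R^q$ such that $\R^q/\Lambda_\alpha$, with the flat metric induced at time $t_1$, is isometric to $\partial_\alpha P$. By invariance, the metric descends to $[0,t_1]\times X/\Lambda_\alpha$. At $t=t_1$ it fits smoothly with the metric on $\Omega$, where $t$ increases towards the interior of $\Omega$.

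These choices identify $\partial U=\partial\Omega$ with the disjoint union of the $X/\Lambda_\alpha$. So $\gamma$ descends to a metric on $\partial U$, which we also call $\gamma$. Theorem \ref{thmD}, applied to each component of $U$ with a small error, gives a pinched metric $g_U$ with $\lambda_1\geq1$ which equals $dt^2+e^{2t}\gamma$ for $t\geq t_2$, say.

Only now do we choose $m$, so large that $t_3=\log\big(s(D/E)^m\big)>t_2$. Cut off $g_U$ at $t=t_3$ and multiply it by $D^{-2m}$. The resulting metric ends with $D^{-2m}C_{s(D/E)^m}$. The cylinders of Proposition \ref{cycle}, divided by the lattices $\Lambda_\alpha$, join it to the germs $C_s$ at the free ends of the cylinders attached to $\Omega$.

We have only inserted collars between $U$ and $\Omega$. So we have obtained a pinched $C^2$ metric on $M$, with $\lambda_1\geq\kappa_*/2$. Multiply it by $\kappa_*/4$. Then $\lambda_1\geq2$. Since $\kappa_*b_*^2\geq\frac12$, the volume of $\Omega$ is now at least $c(n)V(g_Y)$, which is as large as we please. A smooth metric sufficiently close to this one in $C^2$ has all the required properties.
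\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose $L>L_n$ and $\varepsilon>0$ with $L+(n-2)\varepsilon<\sqrt n+\frac32$, and put $c_n=n+\sqrt n+\frac12$. The metrics of Theorem \ref{thmA} satisfy $\lambda_1\geq1$ and
$$-R_g=\sum_i\lambda_i<\big(1+(n-2)(1+\varepsilon)+L\big)\lambda_1<c_n\lambda_1 .$$
This is the second assertion. For $n\geq5$ we have $c_n<2(n-1)$, and \eqref{schouten} gives
$$-(n-2)A_g\geq\left(\lambda_1+\frac{R_g}{2(n-1)}\right)g\geq\left(1-\frac{c_n}{2(n-1)}\right)g>0 .$$
Multiplying $g$ by a constant which depends only on $n$, we obtain $A_g\leq-\frac12g$. The volume is still arbitrarily large.
\end{proof}

\section{Prescribing the \texorpdfstring{$\sigma_k$}{sigma k}-curvature}\label{sec6}

Write $F(g)=(-1)^k\sigma_k(g)$. We show that $F$ can be decreased to any positive function by a $C^1$-small change of the metric. For approximate statements of this kind on the scalar curvature, see Lohkamp \cite{L2}, and F. Aliouane, L. Rifford and M. Theilli\`ere \cite{ART}, who use convex integration. We add a rapidly rotating wave in the manner of Nash \cite{Nash}, and then remove the error by a conformal change.

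\begin{proposition}\label{prescribe}
Let $(M^n,g)$ be closed and negative $k$-admissible, where $n\geq3$ and $2\leq k\leq n$. Let $f$ be a smooth function with $0<f<F(g)$. Then $g$ is a $C^1$ limit of smooth negative $k$-admissible metrics $\tilde g$ with $F(\tilde g)=f$.
\end{proposition}

\begin{proof}
The function $F(g)-f$ is a finite sum of squares of smooth functions, each supported in a coordinate ball. Treating the summands one after the other, it suffices to prove the conclusion when $f=F(g)-\chi^2>0$ and $\chi$ has compact support in a coordinate ball $O$. We identify symmetric tensors with endomorphisms by means of $g$. Let $S=-A_g$, and let $T>0$ be the derivative of $\sigma_k$ at $S$.

\smallskip
\emph{Step 1: a loop in a level set of $\sigma_k$.} Let $\varphi$ be a coordinate function on $O$ and $\xi=d\varphi$. Choose orthonormal $1$-forms $e_1,e_2$ on $O$ which are orthogonal to $\xi$. For $\vartheta\in\R/2\pi\mathbb Z$ put
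$$Z_0=\cos\vartheta\,(e_1\otimes e_1-e_2\otimes e_2)+\sin\vartheta\,(e_1\otimes e_2+e_2\otimes e_1),$$
$$\zeta=-\frac{\langle T,Z_0\rangle}{T(\xi,\xi)},\qquad Z=Z_0+\zeta\,\xi\otimes\xi .$$
Then $Z\neq0$ and $\langle T,Z\rangle=0$. So the numbers $m_i$ in \eqref{garding} have sum zero. They are not all zero, because $\Gamma_k\subset\Gamma_2$ contains no line. Hence the set of $t$ with $S+tZ\in\Gamma_k$ is a bounded interval. On it, $\psi(t)=\sigma_k(S+tZ)$ satisfies $(\log\psi)''<0$, has its maximum at $0$, and tends to zero at the endpoints. Therefore
$$t\longmapsto t\sqrt{\frac{\psi(0)-\psi(t)}{t^2}}$$
is a diffeomorphism of this interval onto $\big(-\sqrt{F(g)},\sqrt{F(g)}\big)$, depending smoothly on $(x,\vartheta)\in O\times\R/2\pi\mathbb Z$. The preimage of $\chi$ has the form $\chi r$, where $r(x,\vartheta)$ is smooth and positive. We conclude that
\begin{equation}\label{loop}
S+\chi rZ\in\Gamma_k,\qquad\sigma_k(S+\chi rZ)=f .
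\end{equation}
Reparametrize the circle by $\theta=2\pi\int_0^\vartheta r^{-1}\big/\int_0^{2\pi}r^{-1}$. Since $Z_0$ and $\zeta$ are linear in $(\cos\vartheta,\sin\vartheta)$, both $rZ_0$ and $r\zeta$ have mean zero in $\theta$. Let $h(x,\theta)$ be the periodic solution, with mean zero, of
$$\partial_\theta^2h=2\chi r\left((n-2)|\xi|^{-2}Z_0+\zeta g\right).$$
It vanishes outside the support of $\chi$.

For large $N$ consider the metric $g+N^{-2}h(x,N\varphi(x))$, which is within $O(N^{-1})$ of $g$ in $C^1$. Up to $O(N^{-1})$, the change in its curvature is linear in $\xi\otimes\xi\otimes\partial_\theta^2h$. The tensor $Z_0$ is trace free and annihilates $\xi$. So the first term changes $Ric_g$ by $-(n-2)\chi rZ_0$ and does not change $R_g$. By \eqref{conf}, the second term changes $-A_g$ by $\chi r\zeta\,\xi\otimes\xi$. Thus the negative of the new Schouten tensor is $S+\chi rZ+O(N^{-1})$.

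\smallskip
\emph{Step 2: improving the approximation.} Put
$$g_N=e^{2u_N}\big(g+N^{-2}h(x,N\varphi)\big),\qquad u_N=\sum_{i=1}^8\left(N^{-i}v_i(x)+N^{-i-2}w_i(x,N\varphi)\right).$$
Here $v_i\in C^\infty(M)$, and $w_i(x,\theta)$ is smooth, periodic in $\theta$, and zero outside the support of $\chi$. Then $F(g_N)=\Phi(x,N\varphi,N^{-1})$ for a smooth function $\Phi$ which is periodic in $\theta$, and independent of $\theta$ outside the support of $\chi$. By \eqref{loop}, $\Phi(x,\theta,0)=f$. Let $\tilde T(x,\theta)>0$ be the derivative of $\sigma_k$ at $S+\chi rZ$. By \eqref{conf}, the coefficient of $N^{-i}$ in the Taylor expansion of $\Phi$ is
\begin{equation}\label{cell}
\tilde T(\xi,\xi)\,\partial_\theta^2w_i+\langle\tilde T,\nabla^2v_i\rangle-2kfv_i+E_i ,
\end{equation}
where $E_i(x,\theta)$ is determined by $g$, $h$ and the $v_j,w_j$ with $j<i$.

Let a bar denote the average in $\theta$ with respect to the probability density proportional to $1/\tilde T(\xi,\xi)$. Outside the support of $\chi$ nothing depends on $\theta$, and the bar is the identity. The equation
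$$\langle\overline{\tilde T},\nabla^2v_i\rangle-2kfv_i=-\overline{E_i}$$
is elliptic and has a negative zeroth order coefficient, so it has a smooth solution on $M$. With this $v_i$, the vanishing of \eqref{cell} prescribes $\partial_\theta^2w_i$ to be a function of mean zero which vanishes outside the support of $\chi$. Let $w_i$ be the periodic solution of mean zero. Doing this for $i=1,\dots,8$, we obtain
$$\|F(g_N)-f\|_{C^1}=O(N^{-8}).$$
The tensors $-A_{g_N}$ stay in a compact subset of $\Gamma_k$, and their first derivatives are $O(N)$.

\smallskip
\emph{Step 3: an exact solution.} Fix $\alpha\in(0,1)$ and define $\mathcal N:C^{2,\alpha}(M)\to C^\alpha(M)$ by $\mathcal N(u)=F(e^{2u}g_N)-f$. Its derivative at $0$ is
$$\mathcal Lu=\langle T_N,\nabla^2_{g_N}u\rangle-2kF(g_N)u,$$
where $T_N$ is uniformly positive definite. The coefficients of $\mathcal L$ are bounded and have derivatives of size $O(N)$. The maximum principle gives $\|u\|_{C^0}\leq C\|\mathcal Lu\|_{C^0}$. Schauder estimates on balls of radius $N^{-1}$ \cite[Chapter 6]{GT} then show that $\mathcal L$ is invertible, with $\|\mathcal L^{-1}\|\leq CN^3$. By \eqref{conf}, the second derivative of $\mathcal N$ is $O(N)$ on the unit ball.

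Hence $\|\mathcal L^{-1}\mathcal N(0)\|\leq C_1N^{-5}$, and the map $u\mapsto u-\mathcal L^{-1}\mathcal N(u)$ has Lipschitz constant $O(N^{-1})$ on the ball of radius $2C_1N^{-5}$. For large $N$ it has a fixed point $u$ in this ball. The metric $\tilde g=e^{2u}g_N$ is negative $k$-admissible and satisfies $F(\tilde g)=f$. It is smooth by elliptic regularity, and $\|\tilde g-g\|_{C^1}=O(N^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $V_0>0$. By Theorem \ref{thmB} and a fixed rescaling, $M$ has a metric $g$ with $A_g<0$, $F(g)>f$ and $V(g)\geq V_0$. Scaling $g$ down increases $F(g)$, so we may assume that $V(g)=V_0$. Proposition \ref{prescribe} now gives smooth negative $k$-admissible metrics with $F=f$ whose volumes tend to $V_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ART} F. Aliouane, L. Rifford and M. Theilli\`ere, \emph{Almost prescribing scalar curvature by mixed convex integration}, arXiv:2505.08384.

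\bibitem{ACS} M. Andrade, T. Cruz and A. Silva Santos, \emph{On the $\sigma_2$-curvature and volume of compact manifolds}, arXiv:2111.08670.

\bibitem{Aubin} T. Aubin, \emph{M\'etriques riemanniennes et courbure}, J. Differential Geom. 4 (1970), 383--424.

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Bohm} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999), 135--177.

\bibitem{Brooks} R. Brooks, \emph{A construction of metrics of negative Ricci curvature}, J. Differential Geom. 29 (1989), 85--94.

\bibitem{Catino} G. Catino, \emph{Metrics of constant negative scalar-Weyl curvature}, arXiv:2101.07572.

\bibitem{CFHZ} J. Chen, Y. Fang, Y. He and J. Zhong, \emph{Volume comparison theorem with respect to sigma-2 curvature}, arXiv:2111.09532.

\bibitem{FG} H. Fang and M. J. Gursky, \emph{Admissibility, topology, and the $\sigma_k$-Loewner--Nirenberg problem}, arXiv:2606.16033.

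\bibitem{GY} L. Z. Gao and S.-T. Yau, \emph{The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. 85 (1986), 637--652.

\bibitem{Garding} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959), 957--965.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, Berlin, 1986.

\bibitem{GL} M. Gromov and H. B. Lawson, Jr., \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem{GV1} M. J. Gursky and J. A. Viaclovsky, \emph{Fully nonlinear equations on Riemannian manifolds with negative curvature}, Indiana Univ. Math. J. 52 (2003), 399--419.

\bibitem{GV2} M. J. Gursky and J. A. Viaclovsky, \emph{Volume comparison and the $\sigma_k$-Yamabe problem}, Adv. Math. 187 (2004), 447--487.

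\bibitem{KW} J. L. Kazdan and F. W. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. 10 (1975), 113--134.

\bibitem{Kwong} K.-K. Kwong, \emph{An improved volume bound under Ricci and scalar curvature lower bounds}, arXiv:2608.19196.

\bibitem{Lai} M. Lai, \emph{A note on $\sigma_k$ maximal conformal volume}, arXiv:2610.33986.

\bibitem{L1} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994), 655--683.

\bibitem{L2} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999), 385--407.

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. 204 (2006), 379--412.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{Thurston} W. P. Thurston, \emph{Three-dimensional geometry and topology}, Vol. 1, Princeton University Press, 1997.

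\bibitem{WZ} W. Wang and J. Zhu, \emph{The metric extension problem under positive and negative curvature conditions}, arXiv:2609.21518.

\bibitem{Yuan1} R. Yuan, \emph{Notes on conformal metrics of negative curvature on manifolds with boundary}, arXiv:2308.05979.

\bibitem{Yuan2} R. Yuan, \emph{The structure of fully nonlinear equations and its applications to prescribed problems on complete conformal metrics}, arXiv:2503.18757.

\end{thebibliography}

\end{document}
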